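\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ob}{\overline\Omega}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}
\title[Creation of oscillations in polyconvex elastodynamics]
{Creation of oscillations in the relaxation and viscosity limits of polyconvex elastodynamics}
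\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stress relaxation, vanishing viscosity and variational time stepping are known to converge to polyconvex elastodynamics while the limiting solution is smooth. We show that outside this regime the limit need not be a weak solution. We construct a smooth, isotropic, frame-indifferent, uniformly polyconvex stored energy in three dimensions and one Lipschitz initial motion, independent of the approximation parameter, for which all three approximations develop oscillations along a subsequence. They converge to an energy-conserving measure-valued solution which is not atomic and whose barycenter violates the balance of momentum. The mechanism is a smooth front that turns stored energy into two trains of circularly polarized waves of arbitrarily short wavelength.
\end{abstract}

\maketitle

\section{Introduction}

A hyperelastic body with stored energy $W$ moves according to the system
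\begin{equation}\label{elas}
\del_t F=\nabla v,\qquad \del_t v=\dv DW(F)
\end{equation}
for the velocity $v=\del_t y$ and the deformation gradient $F=\nabla y$ of the motion $y$. Frame indifference is at odds with convexity of $W$. The customary substitute is polyconvexity \cite{Bal77},
$$
W=\sigma_E\circ\Phi,\qquad \Phi(F)=(F,\cof F,\det F),
$$
with $\sigma_E$ convex on $\R^{19}$. The minors obey conservation laws of their own, so that \eqref{elas} embeds in a larger system with a convex entropy \cite{Qin98,DST01}.

Three dissipative approximations have been studied by means of this embedding. The first is the stress relaxation model of Tzavaras \cite{Tza14},
\begin{equation}\label{relax}
\begin{gathered}
\del_t F=\nabla v,\qquad
\del_t v_i=\del_\alpha\Big(T^A\frac{\del\Phi^A}{\del F_{i\alpha}}(F)\Big),\\
\del_t\big(T-\nabla\sigma_I(\Phi(F))\big)=-\frac1\eps\big(T-\nabla\sigma_E(\Phi(F))\big),
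\end{gathered}
\end{equation}
whose instantaneous and equilibrium potentials are required to satisfy
\begin{equation}\label{hyp}
\nabla^2\sigma_I\ge\gamma_I>\gamma_v\ge\nabla^2(\sigma_I-\sigma_E)>0,\qquad
|\nabla^2\sigma_E|+|\nabla^3\sigma_E|\le M. \tag{h}
\end{equation}
The second is the viscosity approximation
\begin{equation}\label{visc}
\del_tF=\nabla v,\qquad \del_t v=\dv DW(F)+\eps\Delta v .
\end{equation}
The third is the variational scheme of Demoulini, Stuart and Tzavaras \cite{DST01}. With time step $h$, its iterate $(v^j,\Xi^j)$ minimizes
\begin{equation}\label{scheme}
\int\tfrac12|v-v^{j-1}|^2+\sigma_E(\Xi)\,dx
\quad\text{subject to}\quad
\Xi-\Xi^{j-1}=h\,\del_\alpha\Big(\frac{\del\Phi}{\del F_{i\alpha}}(F^{j-1})v_i\Big),
\end{equation}
where $F^j$ is the first block of $\Xi^j$. Each of the three converges to a smooth solution of \eqref{elas} for as long as there is one \cite{Tza14,LT06,MT14}.

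Smooth solutions break down, and a main purpose of such approximations is to determine what happens next. In general they are only known to generate measure-valued solutions \cite{DST01,KV26}, which agree with the classical solution when it exists \cite{DST12}. The question whether the Young measure of a physical approximation must be a Dirac mass goes back to DiPerna \cite{DiP85}. A positive answer would turn these approximations into an existence theory for weak solutions (cf.\ \cite[Problem 12]{Bal02}).

For the $2\times2$ system of longitudinal motions, compensated compactness gives a positive answer for all three types of approximation, under conditions on the nonlinearity \cite{DiP83,Tza99,DST00}. For strictly hyperbolic systems in one dimension with data of small variation, viscosity and Jin--Xin relaxation also converge strongly \cite{BB05,Bia06}. In the other direction, oscillations that are already present in a sequence of initial data can persist, either in linearly degenerate fields \cite{Ser91} or through a non-monotone stress \cite{KLST20,Tza24}. For a non-convex energy, approximate minimizers of a time-stepping scheme can oscillate at once \cite{KV26}. Convex integration yields many weak solutions of elasticity systems \cite{MQ25,LP26}, but does not tell which ones the approximations reach. For a model system in two space dimensions, smooth solutions can mix strongly convergent data \cite{Bre03}, and for gas dynamics there is numerical evidence of non-atomic limits \cite{FKMT17}. We know of no earlier example in which dissipative approximations of polyconvex elastodynamics lose compactness from a fixed datum.

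We prove that the answer is negative (Theorem \ref{main}). There are potentials satisfying \eqref{hyp}, with $W$ isotropic and minimized exactly on $SO(3)$, and one bounded datum, smooth off a plane, with the following property. Along a subsequence, the solutions of \eqref{relax}, \eqref{visc} and \eqref{scheme} generate the same non-atomic Young measure, and their weak limit does not solve \eqref{elas}. Thus polyconvexity, and even a uniformly convex augmented entropy, gives no compactness once the solution is not smooth.

The proof has two parts. The first is a smooth exact solution of \eqref{elas}: a time-periodic front that joins two different strains and emits a wave train on each side. When rescaled it has the width of a shock, but it radiates the energy that a shock would dissipate. We prescribe the motion first and the energy afterwards, as in \cite{SY02,MS16,Tao16}. For plane motions this is possible only if a scalar third-order equation holds, which we solve by the theory of underdetermined elliptic operators \cite{Del10,IMOT25}.

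The second part hides infinitely many fronts, of widths $\delta_n\to0$, in a single datum. The $n$-th front is masked by an oscillation of wavelength comparable to $\eps_n\ll\delta_n$. At $\eps=\eps_n$ the mask is damped within an initial layer, and the front starts to radiate. At the later values of $\eps$ the mask survives and keeps the strain in a region where the material is linear. The device of choosing the viscosities and the finer scales alternately was used for passive scalars in \cite{HT25}.

In Section \ref{secplane} we describe the stored energies and reduce all the equations to plane motions. Section \ref{secfront} contains the construction of the front, and Section \ref{seclayer} the analysis of the initial layer. The theorem is stated and proved in Section \ref{secmain}.

\section{Plane motions of an isotropic polyconvex material}\label{secplane}

\subsection{The stored energy}
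Fix any $a\in(0,1)$ and put $\lambda=1+a$. Let $\bar F$ be the matrix with columns $(1,a,a)^T$, $e_2$, $\lambda e_3$, and set
$$
F(u)=\bar F+u\otimes e_1,\qquad u\in\R^3 .
$$
Minors are affine in each column, so $\Phi(F(u))=\Phi(\bar F)+Bu$ with a constant injective matrix $B$. If $b$ is the first column of $F=F(u)$, then
\begin{equation}\label{invar}
|F|^2=|b|^2+1+\lambda^2,\quad
|\cof F|^2=\lambda^2(1+b_1^2+b_2^2)+b_1^2+b_3^2,\quad
\det F=\lambda b_1 .
\end{equation}

\begin{lemma}\label{lemW}
Let $\eta>0$ be small enough, and let $V\in C_c^\infty(\{|u|<\eta\})$ satisfy $|D^2V|\le\eta$. Then there are smooth potentials $\sigma_E$ and $\sigma_I=\frac\gamma2|\Xi|^2$ satisfying \eqref{hyp} with these properties. The energy $W=\sigma_E\circ\Phi$ is frame-indifferent, isotropic and nonnegative, and it vanishes exactly on $SO(3)$. Up to an affine function of $u$,
\begin{equation}\label{wloc}
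w(u):=W(F(u))=\tfrac12|u|^2+V(u)\qquad\text{for }|u|\le\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $k=2(1+\lambda^2)$ and, for $\Xi=(F,Z,\omega)$,
$$
\sigma_0(\Xi)=\frac1{2k}\big(|F|^2+|Z|^2+(\omega-1)^2-6\omega\big).
$$
Since $F:\cof F=3\det F$, we have $2k\,\sigma_0(\Phi(F))=|F-\cof F|^2+(\det F-1)^2$, which vanishes exactly on $SO(3)$. By \eqref{invar}, $\sigma_0(\Phi(F(u)))=\frac12u_1^2+\frac14u_2^2+\frac1ku_3^2$ up to an affine function.

Let $J(F)=(|F|^2,|\cof F|^2,\det F)$. Because $\lambda\ne1$ and $a\neq0$, \eqref{invar} shows that $u\mapsto J(F(u))$ is a diffeomorphism on a small ball around $0$, whose image we may take to stay away from $J(I)$. Composing its inverse with $J$ gives a smooth function $m$ of the invariants with $m(F(u))=u$ on that ball. Fix a cutoff $\chi$ supported in the ball and equal to $1$ near $0$. Fix also a smooth convex function $\phi_0$ with bounded derivative and with $\phi_0(t)=t^2$ for $|t|\le1$. Set $\phi(t)=\eta^2\phi_0(t/\eta)$ and
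$$
\Theta(u)=\tfrac14\phi(u_2)+\big(\tfrac12-\tfrac1k\big)\phi(u_3)+V(u),\qquad G(F)=(\chi\Theta)(m(F)).
$$
Extended by zero, $G$ is smooth and depends only on the invariants. It is supported in a fixed compact set disjoint from $SO(3)$.

On the ball, $|\Theta|+|D\Theta|\le C\eta$ and $D^2\Theta\ge-\eta$. Hence $|G|\le C\eta$ and $D^2G\ge-C\eta$. For small $\eta$ the function $\sigma_E(\Xi)=\sigma_0(\Xi)+G(F)$ therefore has $\nabla^2\sigma_E\ge1/(2k)$, and $W$ has the stated properties. Finally \eqref{hyp} holds with $\gamma_I=\gamma>\sup|\nabla^2\sigma_E|$ and $\gamma_v=\gamma-1/(2k)$.
\end{proof}

The affine term in \eqref{wloc} does not affect the equations, and we subtract it from $w$. Both $w$ and $\Sigma(u):=(\sigma_I-\sigma_E)(\Phi(F(u)))$ are uniformly convex on $\R^3$, with bounded second and third derivatives.

\subsection{Reduction to one space variable}
We work on $\T^3$, where $\T=\R/4\mathbb Z$. A \emph{plane} solution is one that depends only on $t$ and $x=x_1$ and has $F=F(u)$. Such an $F$ is always a gradient. For plane solutions \eqref{elas} becomes
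\begin{equation}\label{p}
u_t=v_x,\qquad v_t=Dw(u)_x,\qquad u,v\in\R^3 .
\end{equation}
The systems \eqref{relax} and \eqref{visc} both become
\begin{equation}\label{pe}
u_t=v_x,\qquad v_t=(Dw(u)+R)_x ,
\end{equation}
where, respectively,
$$
R=\tau+D\Sigma(u),\quad \tau_t=-R/\eps\qquad\text{or}\qquad R=\eps v_x .
$$
Here $\tau=B^T(T-\nabla\sigma_I(\Phi(F)))$, and the full vector $T$ is recovered from $u$ by a linear ordinary differential equation. The initial stress is always taken at equilibrium, that is, $T(0)=\nabla\sigma_E(\Phi(F(0)))$ and so $\tau(0)=-D\Sigma(u(0))$.

Both versions of \eqref{pe} are semilinear with a globally Lipschitz nonlinearity. For relaxation this is because $D^2(w+\Sigma)=\gamma B^TB$ is constant. For viscosity, let $\pi$ be the primitive of $v-\bar v$ with mean zero, where a bar denotes the spatial mean. Then
$$
\pi_t-\eps\pi_{xx}=-(\eps u-\pi)_t=Dw(u)-\overline{Dw(u)} .
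$$
So data in $L^2$ give a unique global solution, continuous in time with values in $L^2$. If the data are smooth in $x$ and in parameters, so is the solution. Write $U$ for $(u,v)$, or for $(u,v,\tau)$ in the case of relaxation. If $U'$ solves the same system with a forcing term $f$, the $L^2$ energy estimate gives
\begin{equation}\label{lip}
\|(U-U')(t)\|\le Ce^{Ct/\eps}\Big(\|(U-U')(0)\|+\int_0^t\|f\|\,dt'\Big).
\end{equation}
Here and below $\|\cdot\|$ is the $L^2$ norm in space.

In \eqref{scheme} we start from $\Xi^0=\Phi(F^0)$. A uniformly convex functional is minimized over a closed affine subset of $L^2$, so there is exactly one minimizer. If the previous iterate is plane, the minimizer is independent of $x_2$ and $x_3$, and the constraint reads $\Xi^j-\Xi^{j-1}=hBv^j_x$. Hence $\Xi^j=\Phi(F(u^j))$ with
\begin{equation}\label{ph}
u^j-u^{j-1}=hv^j_x,\qquad v^j-v^{j-1}=h\,Dw(u^j)_x .
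\end{equation}
We regard the iterates as a function of time, equal to $(u^j,v^j)$ on $((j-1)h,jh]$.

\subsection{Relative entropy}
For a function $g$ write $g(u|\hat u)=g(u)-g(\hat u)-Dg(\hat u)(u-\hat u)$. In the case of relaxation, define $q$ by $D\Sigma(q)=-\tau$ and put $\Gamma=\Sigma(u|q)$. Then $R=D\Sigma(u)-D\Sigma(q)$, so that $\Gamma$, $|R|^2$, $|u-q|^2$ and $(u-q)\cdot R$ are all comparable. Also $\del_u\Gamma=R$ and $\del_\tau\Gamma=u-q$. In the other two cases put $\Gamma=0$. Solutions of \eqref{pe} satisfy
\begin{equation}\label{energy}
\frac d{dt}\int\tfrac12|v|^2+w(u)+\Gamma\,dx\le-\frac c\eps\|R\|^2,
\end{equation}
and by convexity the energy does not increase along \eqref{ph}.

Given a smooth solution $\hat U=(\hat u,\hat v)$ of \eqref{p}, let
$$
\cH=\int\tfrac12|v-\hat v|^2+w(u|\hat u)+\Gamma\,dx .
$$
This is comparable to $\|U-\hat U\|^2$, where $\hat\tau=-D\Sigma(\hat u)$. The next lemma is the plane case of the estimates in \cite{Tza14,LT06,MT14}.

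\begin{lemma}\label{lemrel}
Let $\hat U$ be smooth on $[0,2t_*]\times\T$. Solutions of \eqref{pe} satisfy $\cH(t)\le C(\cH(t_0)+\eps)$ for $0\le t_0\le t\le t_*$, with $C$ independent of $\eps$. The solution of \eqref{ph} with datum $\hat U(0)$ converges to $\hat U$ in $L^2((0,t_*)\times\T)$ as $h\to0$.
\end{lemma}

\begin{proof}
By \eqref{lip} we may assume that the solution of \eqref{pe} is smooth. The quantity $\cH$ is the sum of the energy and of
$$
\mathcal L=\int\tfrac12|\hat v|^2-v\cdot\hat v-w(\hat u)-Dw(\hat u)\cdot(u-\hat u)\,dx .
$$
The equations give $\mathcal L'=\int\hat v_x\cdot\big(R+Dw(u|\hat u)\big)dx$, and $|Dw(u|\hat u)|\le C|u-\hat u|^2$. With \eqref{energy} this yields $\cH'\le C\cH+C\eps$. For \eqref{ph}, the same computation with difference quotients has an error $O(h)$, since the iterates are bounded in $L^2$. It gives $\cH^j-\cH^{j-1}\le Ch\cH^j+Ch^2$. Gronwall's inequality concludes the proof in both cases.
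\end{proof}

\section{A front that radiates}\label{secfront}

We write $u=(p,z)\in\R\times\R^2$ and
$$
r=\tfrac12(u-v),\qquad l=\tfrac12(u+v).
$$
Where $w=\frac12|u|^2$, the system \eqref{p} says that $r$ travels with speed $1$ and $l$ with speed $-1$. This section is devoted to the following result.

\begin{proposition}\label{front}
For every $\eta>0$ there exist $V\in C_c^\infty(\R^3)$ with $|D^2V|\le\eta$, numbers $s>1$ and $p_*,\rho_0,\rho_1,\rho_2>0$ with $\rho_0+\rho_1<\rho_2\le\eta/6$, and a smooth solution $U^*$ of \eqref{p} on $[0,\infty)\times\R$ for $w=\frac12|u|^2+V$, such that:
\begin{itemize}
\item[(i)] $V$ is supported in $\{|u|<\rho_0\}$, and $|r|\le\rho_2$, $|l|<\rho_1$ along $U^*$.
\item[(ii)] $U^*$ equals a constant $U_-$ for $x\le t-1$ and a constant $U_+$ for $x\ge s^2t+1$. At $U_-$ one has $|r|=\rho_2$ and $l=0$.
\item[(iii)] There are non-constant uniform circular motions $\zeta_\pm:\R\to\R^2$ about the origin with the following properties. For $t+1\le x\le st-1$,
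$$
u=(0,\zeta_-(x-t)),\qquad v=-u,\qquad Dw(u)=u .
$$
For $st+1\le x\le s^2t-1$, with $\zeta_+=\zeta_+(x-s^2t)$,
$$
u=(p_*,\zeta_+),\qquad v=-(sp_*,s^2\zeta_+),\qquad Dw(u)=(s^2p_*,s^4\zeta_+).
$$
\item[(iv)] $Dw(0)=0$ and $Dw(p_*,0)\ne(s^2p_*,0)$.
\end{itemize}
\end{proposition}

Until the last step of the construction we use units in which the front has speed $1$.

\subsection{The compatibility equation}
For a small $\beta>0$ let $\xi=x-t$ and $\vp=\beta(x+t)$. We consider vector fields $Q(\xi,\vp)$ on the cylinder $\cC=\R\times\R/2\pi\mathbb Z$ and put
$$
u=Q_{xx},\qquad v=Q_{xt},\qquad g=Q_{\xi\vp}.
$$
Then $u_t=v_x$ and $v_t=(Q_{tt})_x$, with $Q_{tt}=u-4\beta g$. So $(u,v)$ solves \eqref{p} for $w=\frac12|u|^2-4\beta\Pi$, provided that $D\Pi(u)=g$. This requires the form $g\cdot du$ to be exact.

Since $u=Q_{\xi\xi}+2\beta g+\beta^2Q_{\vp\vp}$, the form is closed if and only if
\begin{equation}\label{N}
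N(Q):=g_\vp\cdot u_\xi-g_\xi\cdot u_\vp
=\sum_j\big(\det\nabla^2\del_\xi Q_j-\beta^2\det\nabla^2\del_\vp Q_j\big)
\end{equation}
vanishes. The Hessians are taken in $(\xi,\vp)$, and we use \eqref{N} for any number of components. Integration by parts in $\vp$ gives
\begin{equation}\label{mean}
\oint g\cdot u_\vp\,d\vp=\tfrac12 E_Q',\qquad
\oint N(Q)\,d\vp=-\tfrac12E_Q'',\qquad
E_Q(\xi):=\oint|Q_{\xi\vp}|^2-\beta^2|Q_{\vp\vp}|^2\,d\vp .
\end{equation}

We look for a steep ramp in the first component, of the form
\begin{equation}\label{ansatz}
Q=\Big(\tfrac K6(\xi+\ell+2)^3+K^{-1}P,\ Q_\perp\Big),\qquad Q_\perp\in\R^2,
\end{equation}
where $K$ is large and $\ell$ is fixed below. With $\mu=K^{-2}$, the equation $N(Q)=0$ becomes
\begin{equation}\label{Feq}
\cF(\mu;P,Q_\perp):=P_{\xi\vp\vp}+\mu N(P)+N(Q_\perp)=0 .
\end{equation}

\subsection{The solution for an infinitely steep ramp}
We solve \eqref{Feq} explicitly for $\mu=0$. Write vectors of $\C^2$ as $H=H_+e_++H_-e_-$, with $e_\pm=(1,\pm i)/\sqrt2$. Then $|H|^2=|H_+|^2+|H_-|^2$, and the bilinear product is $H\cdot\tilde H=H_+\tilde H_-+H_-\tilde H_+$. The curve $\vp\mapsto\re(He^{i\vp})$ is a nondegenerate ellipse exactly when $|H_+|\ne|H_-|$. It is a circle when $H_-=0$.

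Choose $\ell\ge2$ and smooth real functions $f$ and $\psi$ as follows. The function $f$ is odd and supported in $[-\ell,\ell]$, it equals $\sin\alpha$ for $|\alpha|\le1$, and $|f'|\le3/5$, $|f''|\le1$ for $|\alpha|\ge1$. The function $\psi$ is even, it equals $\alpha^2$ for $|\alpha|\le1$, and $\psi'\ge2$ for $\alpha\ge1$, $\psi'=3$ for $\alpha\ge\ell$. Define $H^0(\alpha)$ by
$$
H^0_-=f,\qquad (H^0_+)'=\operatorname{sign}(\alpha)\sqrt{1-f'^2}\;e^{-i\psi},
$$
with the constant of integration chosen so that $H^0_+$ is a multiple of $e^{-3i\alpha}$ for $\alpha\ge\ell$.

Then $H^0$ is smooth, it is analytic on $(-1,1)$, $H_+^0$ is even, and $|(H^0)'|=1$. Moreover
$$
|(H^0_+)''|>|(H^0_-)''|\quad\text{everywhere}.
$$
For $|\alpha|\le1$ this reads $\cos^2\alpha+4\alpha^2\sin^2\alpha>\sin^2\alpha$, and for $|\alpha|\ge1$ it follows from $\frac45\cdot2>1$. The equality $|(H_+^0)'|=|(H_-^0)'|$ holds only at $\alpha=\pm\pi/4$.

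Now let $H(\xi)=H^0(\alpha(\xi))$, where $\alpha'=(1+\beta^2|H^0(\alpha)|^2)^{1/2}$ and $\alpha(0)=0$. The parities of the components are preserved, and
\begin{equation}\label{H}
|H'|^2-\beta^2|H|^2=1,\qquad
H=\text{const}\cdot e^{-i\kappa|\xi|}e_+\ \text{ for }|\xi|\ge\ell,\qquad \kappa=\sqrt{9+\beta^2}.
\end{equation}
As $\beta\to0$, $H\to H^0$ smoothly on compact sets. So for small $\beta$, both $H''$ and $(\del_\xi+i\beta)^2H$ define nondegenerate ellipses for every $\xi$. We fix such a $\beta$ and put
$$
Q^0=\re(He^{i\vp}).
$$

For a complex function $k(\xi)$ one has
$$
\det\nabla^2\re(ke^{i\vp})=-\tfrac14(|k|^2)''-\tfrac12\re\big((kk''-k'^2)e^{2i\vp}\big).
$$
By \eqref{N} and \eqref{H} it follows that
$$
N(Q^0)=-\tfrac12\re(\Delta e^{2i\vp}),\qquad
\Delta=H'\cdot H'''-H''\cdot H''+\beta^2(H\cdot H''-H'\cdot H').
$$
Since $H_+$ is even and $H_-$ is odd, $\Delta$ is odd, and it is supported in $[-\ell,\ell]$. Hence
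$$
P^0=-\tfrac18\re\Big(e^{2i\vp}\int_{-\ell}^\xi\Delta\Big)
$$
vanishes for $|\xi|\ge\ell$, and $\cF(0;P^0,Q^0)=0$.

\subsection{An underdetermined linear problem}
To pass to $\mu>0$ we need corrections with compact support. The following lemma belongs to the theory of Bogovskii-type operators; see \cite{Del10,IMOT25} for more general results. We include a proof because we use the form of the parametrix.

Let $\Omega\subset\cC$ be a bounded connected open set with smooth boundary. Denote by $H^k_{\Ob}$ the space of functions in $H^k(\cC)$ supported in $\Ob$, which is the closure of $C_c^\infty(\Omega)$.

\begin{lemma}\label{lemlin}
Let $Lq=\sum_{j=1}^3L_jq_j$, where the $L_j$ are third-order operators with smooth real coefficients. Assume that at no point of $\Ob$ their principal symbols have a common zero in $\C^2\setminus\{0\}$.
\begin{itemize}
\item[(a)] There are operators $\cR$ and $\cT$ that preserve support in $\Ob$ and satisfy $L\cR f=f+\cT f$ for $f$ supported in $\Ob$. For every $k$ they are bounded from $H^k(\cC)$ to $H^{k+3}(\cC)^3$ and to $H^{k+1}(\cC)$, respectively. The operator $\cR$ is a finite sum of products of translation invariant operators and multiplications by functions in $C_c^\infty$.
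\item[(b)] A distribution $\psi$ in $\Omega$ with $L_j^*\psi=0$ for all $j$ is smooth. If it vanishes on an open subset, it vanishes in $\Omega$.
\item[(c)] The range of $L:(H^{k+3}_{\Ob})^3\to H^k_{\Ob}$ is closed and of finite codimension. Every functional that annihilates it is a distribution as in {\rm(b)}.
\end{itemize}
\end{lemma}

\begin{proof}
At each point, two suitable linear combinations of the symbols are coprime binary cubics. Their resultant is nonzero, so every binary quintic is a combination of the symbols with quadratic coefficients. A smooth family of surjective linear maps has a smooth right inverse. Hence near $\Ob$, for each multi-index $\gamma$ of length $5$,
\begin{equation}\label{bezout}
\del^\gamma=LP_\gamma+T_\gamma ,
\end{equation}
where $P_\gamma$ and $T_\gamma$ are differential operators of orders at most $2$ and $4$. We cut off their coefficients away from $\Ob$.

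Transposing \eqref{bezout} expresses the fifth derivatives of a solution $\psi$ linearly through its derivatives of order at most four. So $\psi$ is smooth, and its $4$-jet solves a linear ordinary differential equation along every curve. This proves (b).

Cover $\Ob$ by finitely many open sets $O_i$ for which there are small closed convex sectors $S_i$, with vertex at the origin, such that $(O_i\cap\Ob)+5S_i\subset\Ob$. Let $\vartheta_i$ be a subordinate partition of unity near $\Ob$. Consider a vector field $X|X|^{-2}\vartheta(X/|X|)\chi(|X|)$ supported in $S_i$, where $\vartheta$ is smooth with integral $1$ on the unit circle and $\chi=1$ near $0$. Its divergence is $\delta-m$ with $m$ smooth, and convolution with it gains one derivative. Taking the fifth convolution power of $\delta-m$, we obtain
$$
\delta=\sum_{|\gamma|=5}\del^\gamma k_{i\gamma}+m_i .
$$
All kernels here are supported in $5S_i$, $m_i$ is smooth, and convolution with $k_{i\gamma}$ gains five derivatives. By \eqref{bezout}, (a) holds with
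$$
\cR f=\sum_{i,\gamma}P_\gamma\big(k_{i\gamma}*(\vartheta_if)\big),\qquad
\cT f=-\sum_im_i*(\vartheta_if)-\sum_{i,\gamma}T_\gamma\big(k_{i\gamma}*(\vartheta_if)\big).
$$

The operator $\cT$ is compact on $H^k_{\Ob}$. So the range of $L$ contains a closed subspace of finite codimension, and is itself such a subspace. Since $C_c^\infty(\Omega)$ is dense, (c) follows.
\end{proof}

\subsection{The solution for a finite ramp}

\begin{lemma}\label{lemnl}
For all small $\mu>0$, equation \eqref{Feq} has a smooth solution $(P,Q_\perp)$ that equals $(0,Q^0)$ for $|\xi|\ge\ell+1$ and tends to $(P^0,Q^0)$ in $C^4$ as $\mu\to0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the linearization.} With $[f,k]=f_{\xi\xi}k_{\vp\vp}+f_{\vp\vp}k_{\xi\xi}-2f_{\xi\vp}k_{\xi\vp}$, the derivative of $\cF$ in $(P,Q_\perp)$ at $(0;P^0,Q^0)$ is
$$
L(q_1,q_\perp)=q_{1,\xi\vp\vp}+\sum_{j=2,3}\big([Q^0_{j,\xi},q_{j,\xi}]-\beta^2[Q^0_{j,\vp},q_{j,\vp}]\big).
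$$
The symbol acting on $q_1$ vanishes only at multiples of the covectors $d\xi$ and $d\vp$. At these two covectors the symbol acting on $q_\perp$ equals $Q^0_{\xi\vp\vp}$ and $-\beta^2Q^0_{\xi\xi\vp}$, respectively. The vector $Q^0_{\xi\xi\vp}=\re(iH''e^{i\vp})$ never vanishes. The vector $Q^0_{\xi\vp\vp}=-\re(H'e^{i\vp})$ vanishes at exactly four points of $\cC$, two for each of the values $\alpha(\xi)=\pm\pi/4$. Near these points $P^0$ and $Q^0$ are analytic.

\emph{Step 2: the four exceptional points.} Near each of them we solve $\cF(\mu;P,Q^0)=0$ for $P$, treating $\mu$ as a further independent variable. We prescribe the Cauchy data of $P^0$ on the line $\xi+\vp=\text{const}$ through the point. At $\mu=0$ the coefficient of the third normal derivative is nonzero. The Cauchy--Kovalevskaya theorem thus gives a solution that is analytic in $(\xi,\vp,\mu)$ near the point and near $\mu=0$. By uniqueness it equals $P^0$ at $\mu=0$.

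Gluing these solutions to $P^0$ with fixed cutoffs gives a smooth family $P^\mu$, which reduces to $P^0$ at $\mu=0$. The error $\cF(\mu;P^\mu,Q^0)$ vanishes for $|\xi|\ge\ell$ and on four fixed small closed discs around the exceptional points. Let $\Omega$ be the band $\{|\xi|<\ell+1\}$ with these discs removed. Lemma \ref{lemlin} applies to $L$ on $\Omega$.

\emph{Step 3: the cokernel.} The equations $L_j^*\psi=0$ read
$$
\psi_{\xi\vp\vp}=0,\qquad -\del_\xi[Q^0_\xi,\psi]+\beta^2\del_\vp[Q^0_\vp,\psi]=0 .
$$
They are solved by $1$ and $\xi$. Consider any solution on the annulus $\ell<\xi<\ell+1$. The first equation gives $\psi=\psi_0(\xi)+\psi_1(\vp)$. Identifying $\R^2$ with $\C$, we have there $Q^0=\text{const}\cdot e^{i(\kappa\xi-\vp)}$. With $n=\psi_0''+\kappa^2\psi_1''$, the second equation becomes
$$
(\beta^2-\kappa^2)n+i(\kappa n_\xi+\beta^2n_\vp)=0 .
$$
Thus $n=0$. Since $\psi_1$ is periodic, $\psi$ is an affine function of $\xi$ on the annulus, and by Lemma \ref{lemlin}(b) on all of $\Omega$. Consequently $L$ maps $(H^6_{\Ob})^3$ onto
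$$
\mathcal X=\Big\{f\in H^3_{\Ob}:\ \int f=\int\xi f=0\Big\}.
$$

\emph{Step 4: existence.} For $q\in(H^6_{\Ob})^3$ let $\mathcal G(\mu,q)=\cF(\mu;P^\mu+q_1,Q^0+q_\perp)$. This is a smooth map into $H^3_{\Ob}$. By \eqref{mean}, the integral of $\mathcal G$ in $\vp$ is $-\frac12(\mu E_P+E_{Q_\perp})''$. By \eqref{H}, $\mu E_P+E_{Q_\perp}$ takes the same constant value on the two ends $\pm\xi\ge\ell+1$. Hence $\mathcal G$ takes values in $\mathcal X$.

The image of $H^3_{\Ob}$ under $L\cR$ has finite codimension in $\mathcal X$, and $L(C_c^\infty(\Omega)^3)$ is dense in $\mathcal X$. So there is a finite-dimensional space $\mathcal Y\subset C_c^\infty(\Omega)^3$ such that $(f,q')\mapsto L(\cR f+q')$ maps $H^3_{\Ob}\times\mathcal Y$ onto $\mathcal X$. The implicit function theorem gives solutions $q=\cR f+q'$ of $\mathcal G(\mu,q)=0$, with $(f,q')\to0$ as $\mu\to0$. In particular $q\to0$ in $H^6\subset C^4$.

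\emph{Step 5: smoothness.} Write $\mathcal G(\mu,q)=Lq+\mathcal N(\mu,q)$. Then $\mathcal N$ is a quadratic polynomial in the third derivatives of $q$ with smooth coefficients, and $D_q\mathcal N(0,0)=0$. The equation is
$$
f+\mathcal N(\mu,\cR f+q')=-\cT f-Lq' .
$$
Let $\mathsf t_e$ denote translation on $\cC$ by $e\in\R^2$. By the form of $\cR$, the map
$$
(e,\tilde f)\longmapsto\tilde f+\mathsf t_e\,\mathcal N(\mu,\cR\mathsf t_{-e}\tilde f+q')
$$
is smooth from $\R^2\times H^3(\cC)$ to $H^3(\cC)$. For small $\mu$ its derivative in $\tilde f$ at $(0,f)$ is close to the identity. It sends $(e,\mathsf t_ef)$ to $-\mathsf t_e(\cT f+Lq')$.

If $f\in H^{3+j}$, this last expression is a $C^{j+1}$ function of $e$ with values in $H^3$. By the implicit function theorem so is $\mathsf t_ef$, and thus $f\in H^{4+j}$. By induction $f$ is smooth, and so is $q$.
\end{proof}

\subsection{Proof of Proposition \ref{front}}
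For the field \eqref{ansatz} given by Lemma \ref{lemnl}, the strain $u=(p,z)$ is
$$
p=K(X+\ell+2),\qquad X=\xi+\mu P_{xx},\qquad z=Q_{\perp,xx}.
$$
The form $g\cdot du$ equals $P_{\xi\vp}\,dX+Q_{\perp,\xi\vp}\cdot dz$, an expression that also makes sense at $\mu=0$. It is closed by \eqref{Feq}, and by \eqref{mean} its period on a circle $\xi=\text{const}>\ell+1$ is zero. So it equals $d\Psi_\mu$ for a function $\Psi_\mu$ on $\cC$. We take $\Psi_\mu=\Psi_0$ on the left end; then $\Psi_\mu\to\Psi_0$ in $C^2$.

\emph{Step 1: the potential for $\mu=0$.} For each $\xi$, the curve $z=\re\big(e^{i\vp}(\del_\xi+i\beta)^2H\big)$ is a nondegenerate ellipse. Therefore $Q^0_{\xi\vp}=A(\xi)z$ for a smooth real matrix $A$. It is symmetric, because $\oint Az\cdot dz=0$. Hence $\Psi_0-\frac12z\cdot Az$ is a function $A_0(\xi)$ of $\xi$ alone. Put
$$
\Pi_0(X,z)=\tfrac12z\cdot A(X)z+A_0(X).
$$
On the surface traced by $(X,z)$, this function equals $\Psi_0$ and has gradient $(P^0_{\xi\vp},Q^0_{\xi\vp})$.

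For $\pm\xi\ge\ell$, \eqref{H} shows that the ellipses are a fixed circle, that $A_0$ is constant, and that $A=a_\pm I$ with $a_\pm=\mp\kappa/(\kappa\mp\beta)^2$. We normalize $A_0=0$ on the left. Note that
\begin{equation}\label{speeds}
1-4\beta a_-=c^2,\qquad 1-4\beta a_+=c^{-2},\qquad c=\frac{\kappa-\beta}{\kappa+\beta}<1 .
\end{equation}
On bounded sets of $z$, the $C^2$ norm of $\Pi_0$ stays bounded as $\beta\to0$.

\emph{Step 2: the potential for $\mu>0$.} The map $Y_\mu(\xi,\vp,\rho)=(X,\rho z)$ is an embedding of $\cC\times[\frac12,2]$ for $\mu=0$. It remains one for small $\mu$, since it converges in $C^2$ and is unchanged for $|\xi|\ge\ell+1$. Take $\chi\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$, and define
$$
\Pi_\mu=\Pi_0+\Big\{\chi(\rho)\Big[\Psi_\mu-\Pi_0(X,z)+(\rho-1)\big(Q_{\perp,\xi\vp}-\del_z\Pi_0(X,z)\big)\cdot z\Big]\Big\}\circ Y_\mu^{-1},
$$
where the second term is extended by zero. Testing against the three partial derivatives of $Y_\mu$, we find
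$$
D\Pi_\mu=(P_{\xi\vp},Q_{\perp,\xi\vp})\quad\text{on }\rho=1 .
$$
Moreover $\Pi_\mu-\Pi_0\to0$ in $C^2$. For $X\le-\ell-1$ one has $\Pi_\mu=\frac12a_-|z|^2$. For $X\ge\ell+1$, $\Pi_\mu$ is independent of $X$, and near the circle it equals $\frac12a_+|z|^2$ plus a constant. We fix a small $\mu$, depending on $\beta$.

\emph{Step 3: the energy.} Let $\chi_1(z)$ be a cutoff, independent of $\beta$, that equals $1$ near all the curves $z(\xi,\cdot)$. Set
$$
V_1(p,z)=\tfrac12(1-c^2)p^2-4\beta\chi_1(z)\Big(\Pi_\mu\big(\tfrac pK-\ell-2,z\big)-\tfrac12a_-|z|^2\Big).
$$
Then $|D^2V_1|\le C\beta$, with $C$ independent of $\beta$, and $V_1$ and $DV_1$ vanish on the plane $p=0$. These properties persist if $V_1$ is multiplied by a cutoff $\chi_2(u/K')$ of arbitrarily large radius $K'$. Let
$$
w_1=\tfrac12c^2|u|^2+\chi_2(u/K')V_1 .
$$
By \eqref{speeds}, $w_1=\frac12|u|^2-4\beta\Pi_\mu$ near any given bounded part of the surface, once $K'$ is large.

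\emph{Step 4: the ends.} For $\pm\xi\ge\ell+1$, the first components of strain, velocity and stress are $(p,-p,p)$ with $p=p(\xi)$. There we may replace $p$ by any smooth nondecreasing continuation. We choose one with $p=0$ for $\xi\le-\ell-3$ and $p=p_*>K(2\ell+3)$ for $\xi\ge\ell+2$. We then take $K'$ so large that the cutoff equals $1$ near the whole surface $0\le p\le p_*$.

On the two ends, by \eqref{H}, the other components are the circularly polarized waves
$$
z=\zeta_-(x-ct),\quad v_\perp=-cz\qquad\text{and}\qquad z=\zeta_+(x-t/c),\quad v_\perp=-z/c ,
$$
with stresses $c^2z$ and $c^{-2}z$. We modify $\zeta_+$ for arguments $\ge\ell+3$, so that it stays on its circle and is constant beyond $\ell+4$. We modify $\zeta_-$ for arguments $\le-\ell-3$, so that it equals a constant $z_*$ below $-\ell-4$ and is otherwise arbitrary.

For $t\ge0$ we have $x-t/c\le\xi\le x-ct$. So the first change takes place where $p=p_*$. The second takes place where $p=0$, and on that plane $Dw_1(u)=c^2u$. We thus have a smooth solution of \eqref{p} for $w_1$ and $t\ge0$. Its strain avoids a neighborhood of $(p_*,0)$. Adding to $w_1$, if necessary, an arbitrarily small bump supported there, we arrange that $Dw_1(p_*,0)\ne(p_*,0)$.

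\emph{Step 5: normalization.} Put $s=1/c$, and replace $u(t,x)$, $v(t,x)$, $w_1$ by $u(st,x)$, $sv(st,x)$, $s^2w_1$. The three speeds $c,1,1/c$ become $1,s,s^2$. The energy becomes $\frac12|u|^2+V$, with $V\in C_c^\infty$ and $|D^2V|\le C\beta\le\eta$ if $\beta$ was chosen small enough.

Where $\zeta_-$ was modified, $l=0$ and $r=u$. So $\rho_0$ and $\rho_1$ can be fixed independently of that modification. We then choose it so that $\rho_2:=|z_*|$ exceeds $\rho_0+\rho_1$ and bounds $|r|$ everywhere. Next we rescale $(t,x)$ by the factor $\ell+4$. Finally we replace $(u,v)$ and $V$ by $\varkappa(u,v)$ and $\varkappa^2V(\cdot/\varkappa)$, with $\varkappa$ so small that $\rho_2\le\eta/6$. This leaves the bound on $D^2V$ unchanged, and (i)--(iv) hold. \qed

\section{Damping of oscillations in an initial layer}\label{seclayer}

We return to the globally defined energy $w$ of Lemma \ref{lemW}. The aim is to show that the approximations forget an oscillation of wavelength comparable to $\eps$, whatever its amplitude. We begin with the cell problem.

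\begin{lemma}\label{lemcell}
Consider a smooth $2\pi$-periodic solution of \eqref{pe} with $\eps=1$. Let $\cH$ be its entropy relative to the constant state $(\bar u,\bar v)$ formed by its means. Then $\cH(t)\le C\cH(0)/t$.
\end{lemma}

\begin{proof}
The means are conserved. By \eqref{energy}, $\cH$ is nonincreasing and $\int_0^\infty\|R\|^2dt\le C\cH(0)$. Set
$$
I_u=\int_0^t\|u-\bar u\|^2dt',\qquad I_v=\int_0^t\|v-\bar v\|^2dt',
$$
and let $\pi$ be the primitive of $v-\bar v$ with mean zero. Then $\pi_t=S-\bar S$, where $S=Dw(u)+R$. Uniform convexity gives
$$
\frac d{dt}\int(u-\bar u)\cdot\pi\,dx\ge-\|v-\bar v\|^2+c\|u-\bar u\|^2-C\|R\|^2,
$$
so that $I_u\le C(I_v+\cH(0))$.

For viscosity, $I_v\le C\cH(0)$ by Poincar\'e's inequality. For relaxation we use $|u-q|+|q_t|\le C|R|$ to obtain
$$
\frac d{dt}\int(u-q)\cdot\pi\,dx\le-\|v-\bar v\|^2+C\|R\|\big(\|v-\bar v\|+\|u-\bar u\|+\|R\|\big).
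$$
Hence $I_v\le C\cH(0)+C\cH(0)^{1/2}(I_u+I_v)^{1/2}$.

In both cases $I_u+I_v\le C\cH(0)$. Since $\Gamma\le C|R|^2$, it follows that $t\cH(t)\le\int_0^t\cH\,dt'\le C\cH(0)$.
\end{proof}

\begin{lemma}\label{lemlayer}
Let $\hat U$ be a smooth solution of \eqref{p} on $[0,2t_*]\times\T$. Let $I\subset\T$ be an interval, and let $\Omega_0:\R\to\R^6$ be smooth and $2\pi$-periodic with mean zero. Then the solutions of \eqref{pe} with data
$$
(u,v)(0,x)=\hat U(0,x)+\mathbf 1_I(x)\,\Omega_0(x/\eps)
$$
converge to $\hat U$ in $L^2((0,t_*)\times\T)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
Fix $\Theta>1$ and a function $\chi\in C_c^\infty(\operatorname{int}I)$ with $0\le\chi\le1$. For each $x$, let $\mathcal U(\theta,x,\xi)$ solve \eqref{pe} with $\eps=1$ in the variables $(\theta,\xi)$, with datum $\hat U(0,x)+\chi(x)\Omega_0(\xi)$. This function is smooth in all variables. Therefore $\mathcal U(t/\eps,x,x/\eps)$ solves \eqref{pe} for $t\le\eps\Theta$, up to a forcing that is bounded independently of $\eps$. By \eqref{lip},
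$$
\limsup_{\eps\to0}\|U^\eps(\eps\Theta)-\mathcal U(\Theta,\cdot,\cdot/\eps)\|\le Ce^{C\Theta}\|\mathbf 1_I-\chi\| .
$$
By averaging and Lemma \ref{lemcell},
$$
\lim_{\eps\to0}\|\mathcal U(\Theta,\cdot,\cdot/\eps)-\hat U(0)\|^2
=\frac1{2\pi}\int_\T\int_0^{2\pi}|\mathcal U(\Theta,x,\xi)-\hat U(0,x)|^2d\xi\,dx\le\frac C\Theta,
$$
with $C$ independent of $\chi$ and $\Theta$.

Letting $\chi\to\mathbf 1_I$, we find that the entropy relative to $\hat U$ satisfies $\limsup_{\eps\to0}\cH(\eps\Theta)\le C/\Theta$. Lemma \ref{lemrel} extends this bound to $\eps\Theta\le t\le t_*$. The interval $t\le\eps\Theta$ contributes $O(\eps\Theta)$, by \eqref{energy}. Since $\Theta$ is arbitrary, the lemma follows.
\end{proof}

For the variational scheme a single step is enough.

\begin{lemma}\label{lemstep}
Fix $h>0$. If the data of \eqref{ph} converge weakly in $L^2$, then each iterate with $j\ge1$ converges strongly in $L^2$ to the corresponding iterate of the limit datum.
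\end{lemma}

\begin{proof}
It suffices to treat $j=1$. Let $Y^0$ be the primitive of $u^0-\bar u^0$ with mean zero, and let $Y=Y^0+hv^1$. Then $u^1=\bar u^0+Y_x$ and
$$
Y-h^2Dw(\bar u^0+Y_x)_x=Y^0+hv^0 .
$$
The means $\bar u^0$ converge, $Y^0$ converges strongly in $L^2$, and the right-hand side converges strongly in $H^{-1}$. Since $Dw$ is Lipschitz and uniformly monotone, $Y$ converges strongly in $H^1$.
\end{proof}

\section{Non-compactness theorem}\label{secmain}

We can now state the main result. Recall that the plane solutions of \eqref{relax}, \eqref{visc} and \eqref{scheme} exist globally and are uniquely determined by their data.

\begin{theorem}\label{main}
There exist smooth potentials $\sigma_E,\sigma_I$ satisfying \eqref{hyp}, for which $W=\sigma_E\circ\Phi$ is frame-indifferent, isotropic, nonnegative and zero exactly on $SO(3)$, together with
\begin{itemize}
\item a bounded plane datum $(v_0,F_0)$ on $\T^3$, smooth outside $\{x_1=0\}$, where $F_0$ is the gradient of an orientation-preserving bi-Lipschitz map,
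\item numbers $t_*>0$ and $s>1$, and sequences $\eps_n\to0$ and $h_n\to0$,
\end{itemize}
such that the following holds. The plane solutions with datum $(v_0,F_0)$ of \eqref{relax} with $\eps=\eps_n$, of \eqref{visc} with $\eps=\eps_n$, and of \eqref{scheme} with $h=h_n$ all generate the same Young measure $\nu$ on $(0,t_*)\times\T^3$, and:
\begin{itemize}
\item[(a)] $\nu$ is a measure-valued solution of \eqref{elas} with datum $(v_0,F_0)$. It is supported in a compact subset of $\{\det F>0\}$ and conserves the total energy.
\item[(b)] In each of the wedges $\{t<x_1<st\}$ and $\{st<x_1<s^2t\}$, $\nu$ is the uniform measure on a circle. Almost everywhere else it is a Dirac mass.
\item[(c)] The weak limit of the approximate solutions is not a distributional solution of \eqref{elas}.
\item[(d)] $\nu$ is also generated by a uniformly bounded sequence of smooth solutions of \eqref{elas}, whose data converge to $(v_0,F_0)$ in every $L^p$ with $p<\infty$.
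\end{itemize}
\end{theorem}

\begin{proof}
Take $\eta$ small, $V$ and $U^*$ from Proposition \ref{front}, and the potentials from Lemma \ref{lemW}. All plane states used below have $|u|<\eta$, where \eqref{wloc} holds. The set of states
$$
\mathcal S=\{\rho_0+\rho_1<|r|<5\rho_2,\ |l|<\rho_1\}
$$
is open and connected, and it contains $U_-$. On it $\rho_0<|u|<\eta$, so there $w=\frac12|u|^2$. As $\mathcal S$ is a product in the variables $(r,l)$, the linear wave equation keeps it invariant.

\emph{Step 1: a family of smooth solutions.} Identify $\T$ with $[-1,3)$. We shall choose widths $\delta_1=1/10$ and $\delta_{n+1}\le\delta_n/2$. They determine points $\xi_1=0$, $\xi_{n+1}=\xi_n+2\delta_n$, intervals $I_n=[\xi_n,\xi_{n+1}]$, and a limit $\xi_*=\lim\xi_n<1/2$. We shall also choose smooth maps $M_n:I_n\to\mathcal S$, equal to $U_-$ near the endpoints of $I_n$.

Fix a smooth function $U^{\rm out}$ on $[1,3]$, with values on the segment from $U_+$ to $U_-$, that equals $U_+$ near $1$ and $U_-$ near $3$. Define smooth data by
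$$
U_0^n(x)=\begin{cases}
U_-&\text{on }[-1,0],\\
M_m(x)&\text{on }I_m,\ m<n,\\
U^*\big(0,(x-\xi_n-\delta_n)/\delta_n\big)&\text{on }I_n,\\
U_+&\text{on }[\xi_{n+1},1],\\
U^{\rm out}(x)&\text{on }[1,3].
\end{cases}
$$
Choose $t_*<1/(4s^2)$ so small that the following holds up to time $2t_*$: the local smooth solution issuing from $U^{\rm out}$ exists, has $|u|<\eta$, and stays constant near $x=1$ and $x=3$.

Let $U^n_{\rm lin}$ solve the linear wave equation on the line, with datum $M_m$ on $I_m$ for $m<n$ and $U_-$ elsewhere. It takes values in $\mathcal S$, so it solves \eqref{p}. It equals $U_-$ for $x\ge\xi_n+t$, while the rescaled front equals $U_-$ for $x\le\xi_n+t$. Hence
\begin{equation}\label{Un}
U^n(t,x)=U^n_{\rm lin}(t,x)+U^*\Big(\frac t{\delta_n},\frac{x-\xi_n-\delta_n}{\delta_n}\Big)-U_-
\end{equation}
solves \eqref{p} for $|x|\le1$. Together with the solution issuing from $U^{\rm out}$, it forms a smooth solution $U^n$ on $[0,2t_*]\times\T$ with datum $U^n_0$. These solutions are bounded uniformly in $n$.

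\emph{Step 2: the choice of the datum.} Let $\Omega_0(\xi)$ be the periodic state with $r=3\rho_2(\cos\xi,\sin\xi,0)$ and $l=0$. Suppose that $\delta_1,\dots,\delta_n$ and $M_1,\dots,M_{n-1}$ have been chosen, so that $U^n$ is defined. Put
$$
U_0^{n,\eps}=U_0^n+\mathbf 1_{I_n}\Omega_0(x/\eps).
$$
By Proposition \ref{front}(i), on $I_n$ this function has $2\rho_2\le|r|\le4\rho_2$ and $|l|<\rho_1$. Its values there lie in $\mathcal S$.

Distances between solutions are measured in $L^2((0,t_*)\times\T)$. By Lemma \ref{lemrel}, choose $h_n<1/n$ so that the scheme with datum $U_0^n$ is within $1/n$ of $U^n$. Next use Lemmas \ref{lemlayer} and \ref{lemstep} to choose $\eps_n<1/n$ so that all three approximations with datum $U_0^{n,\eps_n}$ are within $2/n$ of $U^n$. With $\eps_n$ and $h_n$ now fixed, \eqref{lip} and Lemma \ref{lemstep} give $\varrho_n>0$ such that
\begin{equation}\label{ball}
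\begin{gathered}
\text{all three approximations are within $3/n$ of $U^n$}\\
\text{for every datum within $\varrho_n$ of $U_0^{n,\eps_n}$ in $L^2$.}
\end{gathered}
\end{equation}
Since $\mathcal S$ is open, bounded and connected, we can choose $M_n$ equal to $U_0^{n,\eps_n}$ except very near the endpoints of $I_n$, with $\|M_n-U_0^{n,\eps_n}\|_{L^2(I_n)}<\varrho_n/2$. Finally choose $\delta_{n+1}\le\delta_n/2$ so small that $2\sqrt{\delta_{n+1}}\,\sup_{\mathcal S}|U-U_+|<\varrho_n/2$.

Let $U_0=\lim U_0^n$. It equals $M_m$ on every $I_m$ and $U_+$ on $(\xi_*,1]$. So it is bounded, and smooth except at $\xi_*$. It differs from $U_0^{n,\eps_n}$ only on $I_n$ and on $[\xi_{n+1},\xi_*]$, and the latter interval has length at most $4\delta_{n+1}$. Hence $\|U_0-U_0^{n,\eps_n}\|<\varrho_n$ for every $n$. By \eqref{ball}, the three approximations with the fixed datum $U_0$ are within $3/n$ of $U^n$. They therefore have the same Young measure and the same weak limit as $(U^n)$.

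We translate $\xi_*$ to the origin and let $(v_0,F_0)=(v_0,F(u_0))$, where $U_0=(u_0,v_0)$. For small $\eta$, $F_0$ is the gradient of a bi-Lipschitz map with positive Jacobian.

\emph{Step 3: the limit.} By \eqref{Un} and Proposition \ref{front}(ii), $U^n$ converges almost everywhere outside $\{t\le x\le s^2t\}$. By Proposition \ref{front}(iii), on compact subsets of each wedge $U^n$ is eventually a circular wave of wavelength proportional to $\delta_n$. This proves (b). Statement (d) is immediate.

We may pass to the limit in the equations and in the energy identity for the bounded smooth solutions $U^n$. This gives
$$
\del_t\langle\nu,u\rangle=\del_x\langle\nu,v\rangle,\qquad
\del_t\langle\nu,v\rangle=\del_x\langle\nu,Dw\rangle,
$$
with datum $U_0$ and constant total energy. The remaining columns of the stress do not enter \eqref{elas}, because nothing depends on $x_2$ or $x_3$. This proves (a).

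It remains to compare $\langle\nu,Dw\rangle$ with $Dw(\langle\nu,u\rangle)$. They agree outside the wedges. In the first wedge both vanish, by Proposition \ref{front}(iii) and (iv). In the second wedge $\langle\nu,u\rangle=(p_*,0)$ and $\langle\nu,Dw\rangle=(s^2p_*,0)$. Therefore
$$
\del_t\langle\nu,v\rangle-\del_xDw(\langle\nu,u\rangle)
=\big((s^2p_*,0)-Dw(p_*,0)\big)\,\del_x\mathbf 1_{\{st<x<s^2t\}} .
$$
By Proposition \ref{front}(iv) this is a nonzero distribution, which proves (c).
\end{proof}

\begin{remark}
By \eqref{ball}, the conclusion is unchanged if $U_0$ is mollified at a scale that tends to zero fast enough with $n$. The solutions of \eqref{relax} are then smooth, as in the convergence theorem of \cite{Tza14}. So it is the smoothness of the limiting solution that cannot be dropped from that theorem. The proof also shows that $\eps_n$ and $h_n$ can be taken from any prescribed sequence tending to zero, with a datum depending on that sequence. The datum can be placed as close as we like to the natural state $(v,F)=(0,I)$, with $W$ depending on the distance.
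\end{remark}

\begin{remark}
The stored energy is constructed for the purpose, and has the quadratic growth in the minors required by \eqref{hyp}. The datum is bounded but not of bounded variation, and the failure is shown along a subsequence. We do not know whether the same can happen for smooth data, for the whole family $\eps\to0$, or for a standard law such as the neo-Hookean one. Nor do we claim that \eqref{elas} has no weak solution with this datum.
\end{remark}

\end{document}
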